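\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\Ent{\mathbf{H}}
\newcommand\I{\mathbf{I}}
\newcommand\Def{\mathbf{D}}
\newcommand\Z{\mathbf{Z}}
\newcommand\R{\mathbf{R}}
\newcommand\eps{\varepsilon}
\newcommand\Rel{\operatorname{Rel}}
\newcommand\Span{\operatorname{Span}}
\newcommand\dist{\operatorname{dist}}
\newcommand\covol{\operatorname{covol}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Expansion of the singularity probability]{On the asymptotic expansion of the singularity probability of random Bernoulli matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that an $n\times n$ matrix of independent random signs is singular is shown to have a complete asymptotic expansion $\sum_i Q_i(n)\rho_i^n$, each term of which comes from relations among boundedly many rows or columns. The main step is that singularity without a relation among at most $n/2$ rows or columns has probability at most $n^{-cn}$.
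\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be an $n\times n$ matrix of independent uniform signs, and write
$$P_n:=\P(\det M_n=0).$$
Pairs of rows or columns that agree up to sign give $P_n\ge(2+o(1))n^22^{-n}$. Vanishing signed sums of four rows or columns contribute about $n^4(3/8)^n$, those of six contribute about $n^6(5/16)^n$, and so on.

Koml\'os \cite{Kom} proved that $P_n=o(1)$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} found the first exponential bound. After improvements in \cite{TV1,TV2,BVW}, Tikhomirov \cite{Tik} obtained $P_n=(1/2+o(1))^n$. A proof of the first order asymptotic $P_n\sim2n^22^{-n}$ was announced by Irmatov (see \cite[Section 2]{Vu}). For further work on sharp asymptotics for discrete random matrices, see \cite{JSS,HSW}.

Behind these results lies the belief that short relations govern $P_n$ to \emph{every} exponential order. This was conjectured by Arratia and DeSalvo \cite{AD}, who developed the corresponding lower bounds; see also Phenomenon I in \cite{Vu}. The purpose of this paper is to prove it.

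\begin{theorem}\label{expansion}
There are rational numbers $\frac12=\rho_1>\rho_2>\dots$ tending to zero, and polynomials $Q_1,Q_2,\dots$ with rational coefficients, such that for every fixed $\eps>0$,
$$P_n=\sum_{i:\,\rho_i\ge\eps}Q_i(n)\rho_i^n+o(\eps^n).$$
Each term is given by a finite inclusion-exclusion over relations among boundedly many rows or columns.
\end{theorem}

The error made by ignoring relations of length greater than $k$ can be identified. Put $\pi_k:=\binom{k}{\lfloor k/2\rfloor}2^{-k}$, so that $\pi_k$ is non-increasing and $\pi_k\le k^{-1/2}$.

\begin{theorem}\label{short}
For every fixed $k\ge1$, the probability that $M_n$ is singular although any $k$ rows and any $k$ columns are linearly independent is $(\pi_{k+1}+o(1))^n$.
\end{theorem}

Relations of length at most $n/2$ yield to a classical argument. Almost all of our work goes into the following estimate.

\begin{theorem}\label{main}
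There is a constant $c>0$ such that for large $n$, the probability that $M_n$ is singular although any $\lfloor n/2\rfloor$ rows and any $\lfloor n/2\rfloor$ columns are linearly independent is at most $n^{-cn}$.
\end{theorem}

\begin{remark}
We know of no earlier super-exponential bound for this event. Our constant $c$ is very small. The example of the all-ones kernel vector suggests that the truth is $n^{-(1/2+o(1))n}$.
\end{remark}

\begin{remark}
The permanent of $M_n$ is conjectured to vanish with super-exponentially small probability \cite{Vu}. A polynomial bound was proved in \cite{TV3} and an exponential one in \cite{HKS}. Theorem \ref{main} is the analogue of this conjecture for the determinant, once short relations are set aside. Our proof relies on linear algebra and does not settle the question for the permanent.
\end{remark}

The usual approach fixes all rows but one and bounds the chance that the last row lies in their span. A non-zero conditional probability of this kind is at least $2^{-n}$. We instead condition on the rare event itself, and estimate in two ways the entropy of a Schur complement of order $m=n^{1-2\eta}$, where $\eta$ is a small constant. Write
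$$h:=\tfrac12n\log n.$$
For the lower bound, we enlarge the matrix by $m$ rows and columns at a time, and gain about $m^2\log n$ in entropy at each stage. The total is about $2mh$. This is in the spirit of Tao and Vu \cite{TV3}, who gain a factor of almost $\sqrt n$ per row in the size of a family of minors. For the upper bound, we resample a small block of the matrix. The new matrix is again singular, and this gives a new equation for the Schur complement of the old one. If the event is not too rare, the equation costs less to describe than it saves.

Section \ref{tools} collects standard tools, and Section \ref{reductions} reduces Theorem \ref{main} to three propositions. These are proved in Sections \ref{structured-sec}--\ref{resample-sec}. Section \ref{endgame} deduces Theorems \ref{expansion} and \ref{short}. Throughout, $n$ is large and logarithms are natural.

\section{Probabilistic tools}\label{tools}

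The first two lemmas say that a random vector avoids a fixed subspace.

\begin{lemma}[Odlyzko \cite{Od}]\label{odl}
Over any field, a vector with independent coordinates, each taking any given value with probability at most $\alpha$, lies in a given subspace of codimension $t$ with probability at most $\alpha^t$.
\end{lemma}

\begin{lemma}[Distance]\label{distance}
If $\xi$ is uniform on $\{0,1\}^q$ and $V$ is an affine subspace of codimension at least $t$, then $\P(\dist(\xi,V)\le\sqrt t/4)=O(e^{-\Omega(t)})$.
\end{lemma}

As in \cite{TV1}, this follows from Talagrand's inequality \cite{Tal}, since the distance is convex and $1$-Lipschitz with mean square at least $t/4$.

We write $\Ent$ for Shannon entropy and $\I$ for mutual information. The data processing inequality gives the following.

\begin{lemma}[Change of measure]\label{change}
If $P$ has relative entropy $D$ with respect to $Q$, then $P(E)\log(1/Q(E))\le D+\log2$ for every event $E$.
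\end{lemma}

For a random vector $\xi\in\{0,1\}^t$, we call $\Def(\xi|W):=t\log2-\Ent(\xi|W)$ its \emph{deficiency} given $W$. This is the relative entropy of $(\xi,W)$ with respect to the law in which $\xi$ is replaced by an independent uniform vector.

\begin{lemma}[Fourier bound]\label{fourier}
Let $\xi$ be uniform on $\{0,1\}^q$, let $\Theta$ be a real $q\times t$ matrix, and let $g\sim N(0,\sigma^2I_t)$. Then for all $y\in\R^t$,
$$\E\exp(-2\pi^2\sigma^2|\xi\Theta-y|^2)\le\E\exp(-2\dist(\Theta g,\Z^q)^2).$$
\end{lemma}

\begin{proof}
The left side equals $\E e^{2\pi i(\xi\Theta-y)\cdot g}$. Average over $\xi$ and use $|\cos\pi x|\le\exp(-2\dist(x,\Z)^2)$.
\end{proof}

Lastly, comparing volumes of Voronoi cells gives a bound for lattice points.

\begin{lemma}[Lattice points]\label{points}
If a lattice $\Lambda$ of rank $d\le n$ contains $d$ independent vectors of length $n^{O(1)}$, then a ball of radius $n^{O(1)}$ contains at most $n^{O(d)}/\covol(\Lambda)$ points of $\Lambda$.
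\end{lemma}

\section{Preliminary reductions}\label{reductions}

Let $\mathbf J$ denote an all-ones matrix. Change the signs of rows and columns of $M_{n+1}$ so that the first row and column consist of ones. The remaining block is $\mathbf J-2A$, where $A$ is a uniform $n\times n$ matrix of zeros and ones. Deleting the first coordinate maps the left and right kernels bijectively to those of $A$. By Hadamard's inequality, every minor of $A$ has magnitude at most $e^h$.

By Lemma \ref{odl}, $A$ has corank at most $n^{0.6}$ outside an event of probability $\exp(-\Omega(n^{1.2}))$. If $A$ is singular, add one row and one column to a largest invertible submatrix. The result has corank one, and its kernel vectors, padded with zeros, are kernel vectors of $A$. There are at most $4^n$ submatrices. So Theorem \ref{main} will follow from
\begin{equation}\label{goal}
\P\left(\begin{array}{c}A\text{ has corank one, and both its kernel vectors}\\ \text{have at least }n/3\text{ non-zero coordinates}\end{array}\right)\le n^{-\Omega(n)}.
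\end{equation}

For a vector $u$ with coordinates in an abelian group and $J\subset[n]$, put
$$\Span(u_J):=\Big\{\sum_{j\in J}\eps_ju_j:\eps_j\in\{0,\pm1\}\Big\}.$$
Call $u\in\R^n$ \emph{structured} if all its coordinates lie in $\Span(u_J)$ for some $J$ with $|J|\le n^{0.3}$.

\begin{proposition}[Structured kernel vectors]\label{structured}
With probability at least $1-n^{-n/30}$, the rows of $A$ do not span a hyperplane whose normal is structured and has at least $n/3$ non-zero coordinates.
\end{proposition}

This is proved in Section \ref{structured-sec}. Let $Z$ be the set of $0/1$ matrices of corank one for which neither kernel vector is structured, and put $c_0:=10^{-4}$. It remains to show that $\P(A\in Z)\le e^{-c_0h/4}$. Suppose for contradiction that, for arbitrarily large $n$,
\begin{equation}\label{Delta}
\Delta:=\log(2^{n^2}/|Z|)\le c_0h/4.
\end{equation}
In the rest of this section and in Sections \ref{conditioned}--\ref{resample-sec}, \emph{the matrix $A$ is uniform on $Z$}. Its law is invariant under row permutations, column permutations and transposition. Set
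$$\eta:=10^{-7},\quad m:=\lfloor n^{1-2\eta}\rfloor,\quad m_0:=\lfloor n^{1-5\eta}\rfloor,\quad R:=\lceil n^{0.6}\rceil,\quad\lambda:=h/m_0.$$
To avoid degeneracies, we append $m_0$ \emph{border rows} and $m_0$ \emph{border columns} of uniform bits, independent of $A$ and of each other. Call the resulting matrix $\tilde A$.

For $0\le p\le n-m$ put $q:=p+m$, and restrict $\tilde A$ to the first $q$ columns and the border columns. Its first $p$ rows are the \emph{core rows}. Let $U\subset\R^{q+m_0}$ be their span. For a list $S=(y_1,\dots,y_t)$ in $\R^{q+m_0}$, define the \emph{relation space}
$$\Rel(S):=\Big\{c\in\R^t:\sum_ic_iy_i\in U\Big\}.$$
Let $S_p(a,b)$ consist of the border rows, the coordinate vectors of the border columns, the rows $p+1,\dots,p+a$, and the coordinate vectors $e_1,\dots,e_b$. Put
$$f_p(a,b):=\Ent(\Rel(S_p(a,b))).$$
The relation space takes the place of a Schur complement, and is defined even when the relevant block is singular.

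\begin{proposition}[The entropy is large]\label{lower}
We have $f_{n-m}(m,m)\ge(2-70\eta)mh$.
\end{proposition}

The proof, in Section \ref{grow-sec}, uses only the size and the symmetries of $Z$.

\begin{proposition}[The entropy is small]\label{upper}
We have $f_{n-m}(m,m)\le(2-c_0/4+o(1))mh$.
\end{proposition}

This is proved in Section \ref{resample-sec}. Since $70\eta<c_0/4$, the two propositions contradict each other. Hence \eqref{Delta} fails, and \eqref{goal} and Theorem \ref{main} follow.

\section{Structured kernel vectors}\label{structured-sec}

We prove Proposition \ref{structured} by Hal\'asz's method \cite{Hal} and the swapping argument of \cite{KKS,TV1}. Let $L:=\lfloor n^{0.1}\rfloor$ and $\mu:=1/(20L^2)$. Let $X$ be uniform on $\{0,1\}^n$. Let $Y$ have independent coordinates, equal to each of $\pm1$ with probability $\mu/2$ and to $0$ otherwise.

Fix a structured $v\in\Z^n$ with at least $n/3$ non-zero coordinates. Put $V:=v^\perp$ and $\phi(\theta):=\dist(\theta v,\Z^n)^2$ for $\theta\in\R/\Z$. Fourier inversion gives
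$$\P(X\in V)\le\int e^{-2\phi},\qquad \P(Y\in V)=\int\prod_i(1-\mu+\mu\cos2\pi\theta v_i)\ge\int e^{-2\phi/L^2}.$$
The $L$-fold sumset of $\{\phi\le t\}$ lies in $\{\phi\le L^2t\}$. As $\int\phi\ge n/36$, the latter set has measure less than one when $L^2t<n/36$. For such $t$, the sumset inequality on the circle \cite{Mac} gives $L|\{\phi\le t\}|\le|\{\phi\le L^2t\}|$. Integrating against $2e^{-2t}\,dt$, we obtain
$$\P(X\in V)\le L^{-1}\P(Y\in V)+e^{-n/(18L^2)}.$$
The variable $Y\cdot v$ takes at most $(2n+1)^{n^{0.3}}$ values. Its Fourier transform is non-negative, so $0$ is a most likely value. Thus $\alpha:=\P(Y\in V)\ge(2n+1)^{-n^{0.3}}$, and $\P(X\in V)\le2\alpha/L$.

Let $r:=\lfloor n/2\rfloor$, and take independent copies $X_1,\dots,X_n$ and $Y_1,\dots,Y_r$. By Lemma \ref{odl}, the $Y_i$ are linearly independent and lie in $V$ with probability at least $(\alpha-(1-\mu)^{n/2})^r\ge(\alpha/2)^r$. If also the $X_i$ span $V$, then $n-1-r$ of them complete the $Y_i$ to a basis of $V$, and the others lie in $V$. Therefore
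$$\P(X_1,\dots,X_n\text{ span }V)\le2^n(4/L)^r\,\P(Y_1,\dots,Y_r,X_1,\dots,X_{n-1-r}\text{ span }V).$$
The events on the right are disjoint as $V$ varies. Summing over $V$ proves the proposition.

\section{The conditioned matrix}\label{conditioned}

Call an event \emph{negligible} if it has probability $O(n^{-10})$. All the variables whose entropy we take are functions of $O(n^2)$ bits, so changing them on a negligible event changes entropies by $o(1)$. By \eqref{Delta}, an event of probability $\exp(-\Omega(n\log^2n))$ for a uniform matrix is negligible for $\tilde A$.

\begin{lemma}[Rows keep most of their entropy]\label{deficiency}
A row of $A$ has deficiency at most $\lambda$ given any $n-m_0$ other rows. The same holds for columns.
\end{lemma}

\begin{proof}
The deficiencies of the successive rows, each given the preceding ones, sum to $\Delta\le h$. By symmetry they are non-decreasing.
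\end{proof}

The bound persists if we delete coordinates, condition on less, or include the border.

\begin{lemma}[Non-degeneracy]\label{regular}
Fix a submatrix $B$ of $A$ with at least as many rows as columns. Let $B^+$ be obtained by appending the border rows, restricted to the same columns. Outside a negligible event:
\begin{itemize}
\item[(a)] $\|\tilde A-\mathbf J/2\|\le\sqrt n\log n$;
\item[(b)] $B$ has nullity less than $R$ modulo every prime, and has fewer than $R$ singular values below $n^{-2}$;
\item[(c)] the rows of $B^+$ generate the full integer lattice, and its least singular value is at least $n^{-5}$.
\end{itemize}
The same holds with rows and columns interchanged.
\end{lemma}

\begin{proof}
For (a) and (b) we bound the failure probability for a uniform matrix. Part (a) follows from Hoeffding's inequality and a net.

If the nullity modulo a prime $\ell$ is at least $R$, then some $R$ columns lie in the span of the remaining columns. This span has codimension at least $R$, so the probability is at most $2^{n-R^2}$ by Lemma \ref{odl}. We sum over $\ell\le e^h$. For larger $\ell$ the rank is the rational rank, which is at least the rank modulo $2$.

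Suppose that $|Bv|\le n^{-2}|v|$ on a subspace of dimension $R$. Choosing a maximal minor, we find a basis of this subspace which is the identity on some $R$ coordinates and has all entries in $[-1,1]$. The corresponding $R$ columns are then within distance $1$ of the span of the remaining ones. By Lemma \ref{distance} this has probability $2^ne^{-\Omega(R^2)}$. This proves (b).

For (c), fix $A$ obeying (b). Modulo any prime, a border row escapes a given proper subspace with probability at least $1/2$. Hence half of the border rows complete $B$ to full rank modulo a given prime with probability $1-e^{-\Omega(m_0)}$. Use the first half with the prime $2$. The rows so far then generate a lattice of index at most $e^h$. Use the second half with each of the $O(h)$ prime divisors of this index. (A similar device appears in \cite{NW}.)

Finally, let $X$ be the border part of $B^+$, and let $V$ be spanned by the right singular vectors of $B$ with singular values below $n^{-2}$. For a fixed unit vector $v$ we have $\P(|Xv|<n^{-1/2}/2)\le2^{-m_0}$. A net of size $n^{O(R)}$ shows that $|Xv|\ge|v|/n$ on $V$ outside a negligible event. A unit vector $v$ with $\dist(v,V)\ge n^{-3}$ has $|Bv|\ge n^{-5}$. Any other unit vector has $|Xv|\ge1/(2n)$, since $\|X\|\le n$.
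\end{proof}

Let $\Gamma$ be the image of $\Z^{q+m_0}$ in the Euclidean space $\R^{q+m_0}/U$, and write $\bar y$ for the image of $y$. Let $S=S_p(a,b)$ with $m\le a+b\le3m$. Let $\|\bar y\|_S$ be the least Euclidean norm of a coefficient vector expressing $\bar y$ in terms of $S$.

\begin{lemma}[Relations determine the lattice]\label{lattice}
Outside a negligible event, the core rows are a basis of $U\cap\Z^{q+m_0}$, and $\Gamma$ has rank $d:=m+m_0$ and covolume at least $e^{-(1+o(1))h}$. Moreover $S$ generates $\Gamma$, and $\|\cdot\|_S$ is within a factor $n^{O(1)}$ of the Euclidean norm.
\end{lemma}

\begin{proof}
By the transposed form of Lemma \ref{regular}(c), the columns of the matrix of core rows generate $\Z^p$. This gives the first claim. The covolume of $\Gamma$ is the reciprocal of that of the core rows, so Hadamard's inequality applies. For the last two claims, apply Lemma \ref{regular}(c) to the first $p+a$ rows and the columns $b+1,\dots,q$. The coordinate vectors of all other columns belong to $S$.
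\end{proof}

On this event we identify $\Gamma$ with $\Z^S/(\Rel(S)\cap\Z^S)$. This group and its norm $\|\cdot\|_S$ depend only on $\Rel(S)$. For a $0/1$ vector $y$, knowing $\Rel(S,y)$ amounts to knowing $\Rel(S)$ and the element $\bar y$ of this group. By Lemma \ref{points},
\begin{equation}\label{trivial}
\bar y\text{ lies in a set of size at most }e^{(1+o(1))h}\text{ determined by }\Rel(S).
\end{equation}
In particular, increasing $a$ or $b$ by one increases $f_p(a,b)$ by an amount in $[0,2h]$.

We also need a small ball estimate. The proof follows the treatment of compressible vectors and arithmetic structure in \cite{RV}. We discard a few directions to make the failure probability small enough to survive the conditioning.

\begin{lemma}[Small ball estimate]\label{smallball}
Let $p\ge\eta n$. Outside a negligible event, $U^\perp$ contains a subspace $K$, depending only on the core rows and orthogonal to the all-ones vector, such that
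$$\sup_y\P_\xi\big(|P_K(\xi-y)|\le n^{13\eta}\big)\le n^{-(1/2-14\eta-o(1))m}.$$
Here $P_K$ is the orthogonal projection and $\xi$ is a uniform $0/1$ vector.
\end{lemma}

\begin{proof}
Let $B$ be the leading $p\times q$ block of $A-\mathbf J/2$. We may assume $\|B\|\le\sqrt n\log n$. The vectors in $\ker B$ with coordinate sum zero form a subspace $K_0\subset\R^q$ of dimension at least $m-1$, which lies in $U^\perp$. Put
$$r:=\lceil\log^2n\rceil,\qquad\rho:=\sqrt m\log n,\qquad\sigma:=\sqrt m\,n^{-13\eta}.$$
In the first two steps, probabilities refer to a uniform matrix.

\emph{Step 1.} Call a unit vector \emph{compressible} if it is within $\log^{-3}n$ of a vector with at most $n^{1-\eta}$ non-zero coordinates. Such vectors can be split into $e^{o(n)}$ classes of diameter at most $4\log^{-3}n$. For each $r$-tuple of classes that contains an orthonormal tuple, fix one, and regard it as a $q\times r$ matrix $\Theta$. If $K_0$ contains $r$ orthonormal compressible vectors, then $\|B\Theta\|_{HS}=o(\sqrt{rn})$ for one of these $\Theta$. This norm is the distance from the block to an affine subspace of codimension $pr$. By Lemma \ref{distance} the total probability is $e^{-\Omega(rn)}$.

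Otherwise, let $K_1$ be the orthogonal complement in $K_0$ of a maximal orthonormal family of compressible vectors. It has codimension less than $r$ and contains no compressible vector.

\emph{Step 2.} Call $\theta$ \emph{resonant} if $\rho\log^4n\le|\theta|\le\sigma\rho$ and $\dist(\theta,\Z^q)\le\rho$. The nearest integer point to a resonant $\theta\in K_1$ has more than $n^{1-\eta}$ non-zero coordinates, so $|\theta|\ge n^{(1-\eta)/2}/2$.

Suppose that $K_1$ contains $r$ orthogonal resonant vectors with norms in $[D,2D]$, where $D$ is a power of two. Their nearest integer points $z_1,\dots,z_r$ can be chosen in at most $O(Dn^{(\eta-1)/2})^{rq}$ ways. For each choice that can arise, fix orthogonal vectors within $\rho$ of the $z_i$, with norms in $[D,2D]$, whose span has no compressible vector. Normalize them to form a matrix $\Theta$. With $\sigma':=D/(\rho\log n)\le\sigma$, we then have
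\begin{equation}\label{resonant}
\sigma'^2\|B\Theta\|_{HS}^2\le4rn.
\end{equation}

All but $n^{1-\eta}$ rows of $\Theta$ have norm at most $\sqrt r\,n^{(\eta-1)/2}$. If $|g|\le\sigma'\log^2n$, the corresponding coordinates of $\Theta g$ have magnitude below $1/2$. Incompressibility then gives $\dist(\Theta g,\Z^q)\ge|g|\log^{-3}n$. By Lemma \ref{fourier}, each row $\beta$ of $B$ satisfies
$$\E\exp(-2\pi^2\sigma'^2|\beta\Theta|^2)\le(\log^3n/\sigma')^r+e^{-\Omega(\log^4n)}\le(n^{o(1)}\rho/D)^r.$$
So \eqref{resonant} has probability at most $(n^{o(1)}\rho/D)^{rp}$. Summing over the $z_i$ and $D$, and using $q-p=o(n)$, we get a total of
$$\big(n^{o(1)}\rho\,n^{(\eta-1)/2}\big)^{rp}=n^{-(\eta/2-o(1))rp}.$$
Outside this event, a maximal orthogonal family of resonant vectors in $K_1$ has $O(r\log n)$ members. Hence $K_1$ has a subspace $K$ with no resonant vector, of dimension $m'=m-O(\log^3n)\le m$.

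\emph{Step 3.} Both exceptional events are negligible for the conditioned matrix. By Lemma \ref{fourier}, the small ball probability is at most $e^{2\pi^2m}\E\exp(-2\dist(\theta,\Z^q)^2)$, where $\theta$ is Gaussian in $K$ with variance $\sigma^2$ in each direction. The regions $|\theta|>\sigma\rho$ and $\dist(\theta,\Z^q)>\rho$ contribute $e^{-\Omega(m\log^2n)}$. Elsewhere $|\theta|<\rho\log^4n$, which has probability $(n^{o(1)}/\sigma)^{m'}$. Since $\sigma\sim n^{1/2-14\eta}$, the lemma follows.
\end{proof}

\section{Growing the entropy}\label{grow-sec}

In this section we prove Proposition \ref{lower}. Two consecutive values of $p$ are linked by an exact identity.

\begin{lemma}[Duality]\label{duality}
For $m\le p\le n-m$ we have $f_p(0,2m)=f_{p-m}(2m,0)$.
\end{lemma}

\begin{proof}
Let $B$ consist of the core rows and the border rows. Let $I$ index the border rows, and let $J$ index the first $2m$ columns and the border columns. The orthogonal complement of $\Rel(S_p(0,2m))$ is
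$$\{((Bv)_I,v_J):Bv\text{ vanishes outside }I\}.$$
Up to signs and order, this is the space of relations among the coordinate vectors indexed by $I$ and the columns indexed by $J$, modulo the other $p-m$ columns. By the symmetries of $\tilde A$, the latter space has the law of $\Rel(S_{p-m}(2m,0))$.
\end{proof}

The gain comes from comparing rows with coordinate vectors. Fix $p\ge\eta n$, write $f=f_p$, and put $s:=\lfloor n^{10\eta}\rfloor$ and $\partial(a,b):=f(a,b)-f(a,b-1)$.

\begin{lemma}[A row is worth more than a coordinate vector]\label{exchange}
Suppose that $a\ge1$, $3m/2\le a+b\le2m$, $p+a\le n-m_0$ and $q-b\le n-m_0$. Then
$$f(a,b)-f(a-1,b)\ge\partial(a,b+s)+(\tfrac12-15\eta)m\log n.$$
\end{lemma}

\begin{proof}
Let $S:=S_p(a-1,b)$, let $x$ be row $p+a$, and let $W$ consist of the earlier rows and the border rows. Put $J:=\{b+1,\dots,b+s\}$ and $W':=(W,x_{J^c})$. Lemma \ref{deficiency} gives $\Def(x_J|W')\le\Def(x|W)\le\lambda$. By subadditivity of entropy and symmetry, $\Def(x_{b+1}|W')\le\lambda/s$.

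Given $W'$, choose $x'$ with the same conditional law as $x$, coupled so that $x'_{b+1}\ne x_{b+1}$ as often as possible. Then $w:=x-x'$ is supported on $J$. By Pinsker's inequality,
\begin{equation}\label{pinsker}
\P(w_{b+1}=0)=\E\big|2\P(x_{b+1}=1|W')-1\big|\le\sqrt{2\lambda/s}.
\end{equation}
Put $F_0:=\Rel(S)$, $F:=\Rel(S,x)$ and $F':=\Rel(S,x')$. As $F$ and $F'$ have the same law and each determines $F_0$,
\begin{equation}\label{split}
f(a,b)-f(a-1,b)=\Ent(F'|F_0)=\Ent(F'|F)+\I(F;F'|F_0).
\end{equation}

\emph{The first term.} Let $T_1:=\Rel(S_p(a,b+s))$, and let $T_0$ be the relation space of the same list without $e_{b+1}$. Then $T_0$ determines $F$, and $\Ent(T_1|T_0)=\partial(a,b+s)$ by symmetry. If $S$ generates $\Gamma$ and $w_{b+1}\ne0$, the identity $x-x'=\sum_{j\in J}w_je_j$ shows that $T_0,F',w$ determine $T_1$. If $w_{b+1}=0$ we use \eqref{trivial}. With \eqref{pinsker}, this gives
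\begin{equation}\label{first}
\partial(a,b+s)\le\Ent(F'|F)+s\log3+2h\sqrt{2\lambda/s}+o(1)=\Ent(F'|F)+o(m).
\end{equation}

\emph{The second term.} We give a test which distinguishes $(F,F')$ from a conditionally independent pair. Define $\|\cdot\|_*$ like $\|\cdot\|_S$, but with every coordinate vector in $S$ multiplied by $\sqrt n$. The test is passed if $\bar x,\bar x'$ lie in the span of $S$ and
\begin{equation}\label{test}
\|\bar x-\bar x'\|_*\le n^{-1/2+12\eta}.
\end{equation}
This depends only on $F$ and $F'$.

We claim that the test is passed with probability $1-o(1)$. Let $B$ consist of the first $p+a-1$ rows, and let $j\in J$. The all-ones vector and the columns of $B$ indexed by $\{b+1,\dots,q\}\setminus\{j\}$ span a space of codimension at least $m/4$. By Lemmas \ref{distance}, \ref{change} and \ref{deficiency}, column $j$ is at distance at least $\sqrt m/8$ from this space, except with probability $O(\lambda/m)=o(1/s)$.

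In that case there is a vector $u$ with coordinate sum zero and $|u|\le8/\sqrt m$, such that $uB$ agrees with $e_j$ on the columns $b+1,\dots,q$. Lemma \ref{regular}(a) gives $|uB|\le|u|\sqrt n\log n$. We cancel the other coordinates of $uB$ using the coordinate vectors in $S$, and find $\|\bar e_j\|_*=O(m^{-1/2}\log n)$. Summing over $j\in J$ proves the claim.

Let $G$ be the indicator of the following event: the subspace $K$ of Lemma \ref{smallball} exists, the rows in $W$ obey the norm bound of Lemma \ref{regular}(a), and $\P(x|W)\le e^m2^{-q-m_0}$. The last condition fails with probability $O(\lambda/m)$ by Lemma \ref{change}. So $G=1$ with probability $1-o(1)$.

Now replace $F'$ by a copy which, given $F_0$, is independent of everything else. Condition on this copy and on $W$. For the test to be passed, the copy must specify a point $\bar y$ in the span of $S$, and \eqref{test} must hold with $\bar y$ in place of $\bar x'$. The projection $P_K$ kills $U$ and the all-ones vector. Hence, if $G=1$, passing the test forces
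$$|P_K(x-y)|\le2\sqrt n\log n\cdot n^{-1/2+12\eta}\le n^{13\eta}.$$
By Lemma \ref{smallball}, the probability that $G=1$ and the test is passed is now at most $e^mn^{-(1/2-14\eta-o(1))m}$. Lemma \ref{change} yields
$$\I(F;F'|F_0)\ge\I(F,G;F'|F_0)-\log2\ge(\tfrac12-14\eta-o(1))m\log n.$$
Together with \eqref{split} and \eqref{first}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let either $p=n-m$ and $a_0=m$, or $\eta n\le p\le n-2m$ and $a_0=2m$. We exchange rows for coordinate vectors one at a time, averaging to absorb the shift by $s$.

For $0\le a\le a_0-m_0$, let $\bar f(a)$ and $\bar\partial(a)$ be the averages of $f(a,b)$ and $\partial(a,b)$ over the $m_0$ values of $b$ with $2m-m_0<a+b\le2m$. Lemma \ref{exchange} applies to these pairs when $a\ge1$. Since $0\le\partial\le2h$, shifting $b$ by $s$ changes the average of $\partial$ by at most $2hs/m_0=o(m)$. Therefore
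$$\bar f(a)-\bar f(a-1)\ge\bar\partial(a)-\bar\partial(a-1)+(\tfrac12-15\eta-o(1))m\log n.$$
Sum over $a$. Removing the averages at the two ends costs $O(m_0h)=o(m^2\log n)$, so
$$f_p(a_0,2m-a_0)\ge f_p(0,2m)+(\tfrac12-16\eta)a_0m\log n.$$
Now alternate this inequality with Lemma \ref{duality}, for $p=n-m,n-2m,\dots$. There are $(1-\eta-o(1))n/m$ stages with $a_0=2m$, and each gains $(1-32\eta)m^2\log n$. The total exceeds $(2-70\eta)mh$.
\end{proof}

\section{Resampling a block}\label{resample-sec}

We turn to Proposition \ref{upper}. We first show that a random linear form in the kernel vector is neither very small nor too divisible. As in inverse Littlewood--Offord theory, we use \emph{dissociated} sets, that is, sets of coordinates whose subset sums are distinct.

For $A\in Z$, let $u$ be a primitive integer left kernel vector. Let $\mathcal G$ be the torsion subgroup of $\Z^n$ modulo the rows of $A$, so that $|\mathcal G|\le e^h$. Put $\kappa:=\exp(-n^{0.3})$.

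\begin{lemma}[Generic linear forms]\label{generic}
The following holds for all $A$ outside a negligible event. Let $I$ be a uniform $m_0$-subset of $[n]$, let $\xi$ be uniform on $\{0,1\}^I$, and let $z$ be an integer depending only on $A$ and $I$. With probability $1-\exp(-\Omega(n^{0.05}))$, the number $\delta:=|z-\sum_{i\in I}\xi_iu_i|$ satisfies
\begin{equation}\label{generic-eq}
\delta\ge\kappa|u|\qquad\text{and}\qquad|\mathcal G/\delta\mathcal G|\le e^{0.999h}.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be a $j\times n$ matrix with entries in $\{0,\pm1\}$ which contains a $j\times j$ identity matrix, where $j\le n^{0.3}$. Every vector in its row space is structured. Since $A\in Z$, the integer matrix $BA$ therefore has rank $j$. Its norm is at most $n^2$. So its maximal minors have magnitude at most $n^{2j}$, and its least singular value is at least $n^{-2j}$.

\emph{Step 1: size.} Let $\hat u:=u/|u|$. We claim that if $|J|<n^{0.1}$, then at least $n^{0.2}$ coordinates of $\hat u$ are further than $2\kappa$ from $\Span(\hat u_J)$. If not, add the exceptional coordinates to $J$. This gives $B$ as above, with $j\le2n^{0.2}$, and $\zeta$ with $|\hat u-\zeta B|\le2\kappa\sqrt n$. Then $|\zeta|\ge1/(2n)$, and so
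$$n^{-2j}/(2n)\le|\zeta BA|\le2\kappa n^{3/2},$$
which is false.

Reveal the elements of $I$ one at a time. Starting from $J=\emptyset$, add an element to $J$ whenever its coordinate is further than $2\kappa$ from $\Span(\hat u_J)$. While $|J|<n^{0.1}$, each step succeeds with probability at least $n^{-0.8}$. By Chernoff's bound we reach $|J|\ge n^{0.1}$, except with probability $e^{-n^{0.1}}$. The subset sums of $\hat u_J$ are more than $2\kappa$ apart. Hence $\P(\delta<\kappa|u|)\le2^{-n^{0.1}}+e^{-n^{0.1}}$.

\emph{Step 2: one modulus.} Let $Q\ge\exp(n^{0.01})$ be an integer. Put $t:=\log Q/\log n$ and $j_0:=\min(t/10,n^{0.1})$. We show that, outside a negligible set of $A$, every such $Q$ satisfies
\begin{equation}\label{modQ}
\P(Q\text{ divides }\delta)\le2^{-j_0}+e^{-n^{0.1}}.
\end{equation}
By the procedure of Step 1, it suffices to show that whenever $|J|<j_0$, at least $n^{0.2}$ coordinates of $u$ lie outside $\Span(u_J)$ modulo $Q$.

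Suppose that all coordinates lie in $\Span(u_{J'})$ modulo $Q$, where $j=|J'|\le n^{0.3}$. Then $u\equiv\zeta B$ and $\zeta BA\equiv0$ for some $B$ as above and some integer vector $\zeta$. Each maximal minor of $BA$ kills $\zeta$ modulo $Q$, and hence kills $u$. As $u$ is primitive, $Q$ divides these minors. Thus $j\ge t/2$. This proves what we need when $Q\ge\exp(n^{0.3})$, since a failure would give such a set $J'$ of size at most $2n^{0.2}$.

For smaller $Q$, take $J'$ to be a maximal dissociated set modulo $Q$. The same argument gives $|J'|\ge t/2$. A fixed vector modulo $Q$ with such a dissociated set kills all columns of a uniform matrix with probability at most $2^{-tn/2}$. The number of vectors for which the required property fails is at most $4^nQ^{2n^{0.2}}3^{tn/10}$. Summing over these vectors and over $Q$ gives at most $\exp(-n^{1.005})$. So failure is negligible, and \eqref{modQ} follows.

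\emph{Step 3: all moduli.} Give each prime power $\ell^i$, $i\ge1$, the weight
$$\omega(\ell^i):=h^{-1}\log|\ell^{i-1}\mathcal G/\ell^i\mathcal G|.$$
The weights sum to at most one, and $\beta:=h^{-1}\log|\mathcal G/\delta\mathcal G|$ is the total weight of the prime powers dividing $\delta$. By Lemma \ref{regular}(b), $\omega(\ell^i)\le h^{-1}R\log\ell$. So the powers of one prime that lie below $\exp(n^{0.1})$ have total weight at most $n^{-0.3}$.

Let $\nu:=\lfloor n^{0.05}\rfloor$, and expand $\beta^\nu$ as a sum over $\nu$-tuples of prime powers. If a tuple has least common multiple below $n^{\nu/50}$, then its members are below $\exp(n^{0.1})$ and involve fewer than $\nu/2$ primes. Such tuples have total weight at most $2^\nu(\nu n^{-0.3})^{\nu/2}$. To the least common multiple of any other tuple we apply \eqref{modQ}. Thus $\E\beta^\nu\le2\cdot2^{-\nu/500}$. Since $2^{-1/500}<0.999$, Markov's inequality finishes the proof.
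\end{proof}

Now let $p=n-m$ and $S:=S_p(m,0)$. Call the rows $p+1,\dots,p+m_0$ \emph{active}. We regard $\bar e_1,\dots,\bar e_m$ as elements of $\Z^S/(\Rel(S)\cap\Z^S)$, and give them a dummy value on the negligible event of Lemma \ref{lattice}. Let $\Sigma$ consist of $\Rel(S)$, the elements $\bar e_1,\dots,\bar e_{m_0}$, and the first $m$ entries of each active row. Then
\begin{equation}\label{chain}
f_{n-m}(m,m)\le\Ent(\Sigma)+\sum_{m_0<j\le m}\Ent(\bar e_j|\Sigma)+o(1).
\end{equation}

\begin{lemma}[Cost of the lattice]\label{cost}
We have $\Ent(\Sigma)\le(1+o(1))mh$.
\end{lemma}

\begin{proof}
By \eqref{trivial}, only $\Rel(S)$ needs attention. Outside a negligible event, $\Rel(S)\cap\Z^S$ is a lattice of rank $m_0$ in $\Z^{m+2m_0}$. Its covolume is the reciprocal of that of $(\Gamma,\|\cdot\|_S)$, and so is at most $e^{(1+o(1))h}$.

Choose $m_0$ coordinates on which a basis has its largest minor, of magnitude $t\le e^{(1+o(1))h}$. The projection to these coordinates is a sublattice $\Lambda\subset\Z^{m_0}$ of index $t$. By Hermite normal form there are at most $t^{m_0}$ such sublattices. Each of the other $m+m_0$ coordinates is a linear form in the chosen ones. By Cramer's rule this form lies in $\Lambda^*\cap[-1,1]^{m_0}$, a set of size at most $3^{m_0}t$. Altogether there are at most $e^{(1+o(1))mh}$ possibilities.
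\end{proof}

\begin{lemma}[Each further column is cheap]\label{cheap}
For $m_0<j\le m$,
$$\Ent(\bar e_j|\Sigma)\le\Delta+(1-c_0/2+o(1))h.$$
\end{lemma}

\begin{proof}
Let $D$ be the block of $A$ in the active rows and the columns $[m_0]\cup\{j\}$, and let $W$ be the rest of $A$. Replace $D$ by a conditionally independent copy $D'$ given $W$, chosen independently of the border. The new matrix $A'$ is again uniform on $Z$. Since $\Ent(D'|\tilde A)=\Ent(D|W)$,
\begin{equation}\label{price}
\I(\bar e_j;D'|\Sigma)\le\Def(D|W)\le\Delta.
\end{equation}

Let $u,v$ be primitive left and right kernel vectors of $A'$, and let $\mathcal G$ be its torsion group. Let $w$ be column $j$ of $A'-A$, and put $\delta:=|u\cdot w|$. By subadditivity and symmetry, column $j$ of $D$ has deficiency at most $\Delta/m_0\le\lambda$ given $W$, and hence given $A'$. If this column were uniform and independent of $A'$, Lemma \ref{generic} would apply to $\delta$, because row symmetry lets us treat the active rows as a random set. As $\lambda=o(n^{0.05})$, Lemma \ref{change} shows that \eqref{generic-eq} holds with probability $1-o(1)$.

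Call an outcome \emph{good} if \eqref{generic-eq} and the conclusion of Lemma \ref{lattice} hold, $A'$ obeys Lemma \ref{regular}(b), and $|u|\le|v|$. By invariance under transposition, this has probability at least $1/2-o(1)$. Fix a value of $(\Sigma,D')$. We shall show that $\bar e_j$ takes at most $e^{(1-c_0+o(1))h}$ values over the good outcomes with this value. Using \eqref{trivial} on the other outcomes, we then get
$$\Ent(\bar e_j|\Sigma,D')\le(1-c_0/2+o(1))h,$$
and \eqref{price} gives the lemma.

Let $Y$ be the $n\times m_0$ block of border entries to the right of $A$, and set
$$A^*:=\begin{pmatrix}A'&Y\\0&I\end{pmatrix}=\begin{pmatrix}I&Y\\0&I\end{pmatrix}\begin{pmatrix}A'&0\\0&I\end{pmatrix}.$$
Its first $p$ rows are the core rows. Call the other rows $y_1,\dots,y_d$, and put $\Phi(c):=\sum_ic_i\bar y_i$ for $c\in\R^d$. The vector $w$ is supported on the active rows, so we may regard it as an element of $\Z^d$. Then
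$$\Phi(c)=\Phi_0(c)+(c\cdot w)\bar e_j,$$
where $w$ and the linear map $\Phi_0$ are determined by $(\Sigma,D')$. So are
$$\Pi:=\Phi_0(w^\perp)\qquad\text{and}\qquad L:=\Phi_0(w^\perp\cap\Z^d).$$
Let $i$ be the first index with $w_i=\pm1$. It is enough to count the values of $x:=\bar y_i$, which satisfies $\|x\|_S\le n^{O(1)}$.

The left kernel of $A^*$ is spanned by $(u,-uY)$. The last $d$ coordinates of this vector form a vector $\tilde u$ which spans $\ker\Phi$, and $|\tilde u\cdot w|=\delta\ne0$. Hence $\Phi_0$ is injective on $w^\perp$, and $\Pi$ is the image of the row space of $A^*$. Putting $b:=e_i-w_i\tilde u/(\tilde u\cdot w)$, we have
\begin{equation}\label{coefficients}
x=\Phi_0(b),\qquad b\in w^\perp,\qquad\delta b\in\Z^d,\qquad|b|\le n^{O(1)}/\kappa.
\end{equation}
We count the good outcomes of two kinds separately.

\emph{Case 1: $|v|\ge e^{c_0h}$.} The integer points in the row space of $A^*$ form a lattice of covolume $|v|$. Thus $\covol(\Pi\cap\Gamma)=|v|\covol(\Gamma)$. The hyperplane $\Pi$ is spanned by the short vectors $\bar y_1,\dots,\bar y_d$. If any outcome of this kind exists, Lemma \ref{points} therefore shows that the fixed set
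$$\{y\in\Pi\cap\Gamma:\|y\|_S\le n^{O(1)}\}$$
has at most $e^{(1-c_0+o(1))h}$ elements. This set contains $x$.

\emph{Case 2: $|v|<e^{c_0h}$.} Now $\delta\le n|u|\le ne^{c_0h}$. Fix the value of $\delta$. By \eqref{coefficients}, the class of $x$ in the fixed group $\Gamma/L$ is killed by $\delta$. The quotient of $\Gamma/L$ by this class is $\Gamma/\Phi(\Z^d)\cong\Z\oplus\mathcal G$. Hence the number of elements of $\Gamma/L$ killed by $\delta$ is at most
$$\delta\,|\mathcal G/\delta\mathcal G|\le\delta e^{0.999h}.$$

Fix the class of $x$ as well, and fix one outcome with these data. By \eqref{coefficients} and injectivity, any other such outcome changes $x$ by $\Phi(c)$, where
$$c\in w^\perp\cap\Z^d,\qquad|c|\le n^{O(1)}/\kappa,\qquad|\Phi(c)|\le n^{O(1)}.$$
Here $\Phi$ and the Euclidean norm refer to the fixed outcome.

The map $\Phi$ has fewer than $R$ singular values below $n^{-4}$. Indeed, $c$ extends linearly to a vector $\hat c$ with $|\hat cA^*|=|\Phi(c)|$. So otherwise $A^*$ would have $R$ singular values below $n^{-4}$, and by the factorization $A'$ would have $R$ below $n^{-2}$. Thus $c$ lies in a rectangular box with $R$ sides of length $n^{O(1)}/\kappa$ and all other sides of length $n^{O(1)}$. This box has at most $n^{O(m)}\kappa^{-R}=e^{o(h)}$ integer points.

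In all, Case 2 gives at most $(ne^{c_0h})^2e^{(0.999+o(1))h}\le e^{(1-c_0)h}$ values of $x$.
\end{proof}

Proposition \ref{upper} follows from \eqref{Delta}, \eqref{chain} and Lemmas \ref{cost} and \ref{cheap}. The proof of Theorem \ref{main} is now complete.

\section{The endgame}\label{endgame}

We return to the unconditioned sign matrix $M_n$. For fixed $k$, call a non-zero integer vector \emph{admissible} if it has at most $k$ non-zero coordinates, each of magnitude at most $k!$. There are $O(n^k)$ such vectors. By Cramer's rule, some $k$ rows or $k$ columns are dependent exactly when there is an admissible left or right kernel vector.

\begin{proof}[Proof of Theorem \ref{short}]
Suppose that $t$ columns form a minimal dependent set. Some $t-1$ rows determine the relation, and all its coefficients are non-zero. By Erd\H{o}s's inequality \cite{Erd}, each other row satisfies it with probability at most $\pi_t$. So such a set exists with probability at most
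$$\binom nt\binom n{t-1}\pi_t^{\,n-t+1}.$$
The sum over $k<t\le\sqrt n$ is at most $(\pi_{k+1}+o(1))^n$. The sum over $\sqrt n<t\le n/2$ is at most $n4^nn^{-n/8}$. Rows are treated in the same way, and Theorem \ref{main} gives the upper bound.

For the lower bound, let $t\in\{k+1,k+2\}$ be even. Condition on the first $t$ columns summing to zero, an event of probability $\pi_t^n=\pi_{k+1}^n$. The rows remain independent, and their possible values span a hyperplane whose normal has $t>k$ non-zero coordinates. So each admissible vector lies in the right kernel with probability $e^{-\Omega(n)}$. It lies in the left kernel with probability at most $2^{t-n}$. Hence, with conditional probability $1-o(1)$, there is no admissible kernel vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
Choose $k$ and $T$ with $\pi_{k+1}<\eps$ and $2^{-T}<\eps$. By Theorem \ref{short}, $P_n$ is within $o(\eps^n)$ of the probability of the union of the events $uM_n=0$ and $M_nv=0$, over admissible $u$ and $v$.

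A space of dimension less than $T$ spanned by admissible vectors is supported on at most $kT$ coordinates. It therefore contains only $O(1)$ admissible vectors. So there is a constant $t$ such that any $t$ of our events involve $T$ independent vectors on the same side. By Lemma \ref{odl}, their intersection has probability at most $2^{-Tn}$. By the Bonferroni inequalities, inclusion-exclusion may be truncated at order $t$ with error $o(\eps^n)$.

Consider an intersection of at most $t$ events. Let $I$ and $J$ be the unions of the supports of its left and right vectors. The constraints split into independent conditions on the rows outside $I$, on the columns outside $J$, and on the block $I\times J$. Thus the probability is
$$\alpha^{n-|I|}\beta^{n-|J|}\gamma,$$
where the rationals $\alpha,\beta,\gamma$ depend only on the pattern of the vectors inside $I$ and $J$, and $\alpha\beta\le1/2$. There are boundedly many patterns, and each occurs $\binom n{|I|}\binom n{|J|}$ times.

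Hence $P_n$ is, up to $o(\eps^n)$, a finite sum of terms $Q(n)\rho^n$, with $Q$ a rational polynomial and $\rho\in[\eps,1/2]$ rational. A sum of this form which is $o(\eps^n)$ vanishes identically. So the terms obtained for different $\eps$ are consistent, and letting $\eps\to0$ gives the expansion.
\end{proof}

\end{document}
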